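# Le Potier's strange duality for the projective plane

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Le Potier's strange duality conjecture on $\mathbb P^2$, for all ranks and Chern classes. Following Belkale, we view the theta divisor as the ramification divisor of a zero-dimensional subobject problem. We show that the Grothendieck trace of this problem inverts the theta pairing. No Verlinde formula and no transversality statement is needed.

## 1. Introduction

We work over $\mathbb C$. For $x\in K(\mathbb P^2)$ write $\operatorname{ch}x=(r_x,d_x,n_x)$ and $\mu_x=d_x/r_x$, with $\mu=+\infty$ for one-dimensional sheaves. Let $M(x)$ be the moduli space of Gieseker semistable sheaves of class $x$.

Let $c,c^*$ be classes of nonzero semistable sheaves such that
$$r_c>0,\qquad \chi(c\otimes c^*)=0,\qquad \mu_c+\mu_{c^*}>-3 .$$
For $\mathcal E\in M(c^*)$ and $\mathcal F\in M(c)$, the higher Tor sheaves and $H^2(\mathcal E\otimes\mathcal F)$ vanish. So $R\Gamma(\mathcal E\otimes \mathcal F)$ is locally given by a square matrix. Its determinant is a section $\theta$ of the product $\lambda_{c^*}(c)\boxtimes\lambda_c(c^*)$ of the two determinant line bundles. This section defines
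$$\mathrm{SD}\colon H^0\big(M(c),\lambda_c(c^*)\big)^*\longrightarrow H^0\big(M(c^*),\lambda_{c^*}(c)\big).$$
Le Potier's conjecture says that SD is an isomorphism whenever $\theta\neq0$; see [Da] and [BGJ, Conjecture 1.1].

**Theorem A.** *If $\theta$ is not identically zero, then $\mathrm{SD}$ is an isomorphism.*

There is also a version with a purely numerical hypothesis. Call $(c,c^*)$ *obstructed* if some exceptional bundle $V$ satisfies
$$-\mu_{c^*}<\mu_V<\mu_c,\qquad \chi(c^*\otimes V)>0,\qquad \chi(V^\vee\otimes c)>0 .$$

**Theorem B.** *Suppose $M(c)$ and $M(c^*)$ have positive dimension.*

1. *If $(c,c^*)$ is not obstructed, then $\mathrm{SD}$ is an isomorphism. This is always the case when $r_{c^*}=0$.*
2. *If $(c,c^*)$ is obstructed, then $\theta=0$.*

### Previous results

Le Potier treated two classes of rank one. Most later work concerns $c$ of rank $r$ with $c_1=0$ and $c_2=n$, paired with $c^*$ of rank $0$ and degree $d$.

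- Danila [Da] proved the cases $r=2$, $n\le5$, $d\le3$.
- Abe [Ab1, Ab2] proved further rank two cases, and cases where $M(c)$ has height zero.
- Yuan [Yu] proved that SD is an isomorphism if $n=r$, $n=r+1$ or $d\le3$, and is injective for all $n\geq r$ and $d$.

When one space is a Hilbert scheme, there are injectivity results under positivity assumptions [BGJ, GL] and Verlinde formulas [GM]. To my knowledge, even the equality of the two dimensions was open in general.

### Method

Belkale [Be, §§2.1, 8.4] uses two facts about a subobject problem $E_i\subset G$, $F_i=G/E_i$, of expected dimension zero:

- $\theta(E_i,F_j)=0$ for $i\ne j$;
- $\theta$ cuts out the ramification divisor of the map that forgets the subobject.

On curves, one deduces strange duality by comparing the number of solutions with a Verlinde number; see also [MO]. We use the second fact to avoid this count. It says that
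$$\Phi(\alpha,\beta)=\sum_i\frac{\alpha(E_i)\,\beta(F_i)}{\theta(E_i,F_i)}$$
is a trace. So $\Phi$ should be regular in $G$, and hence constant. The first fact gives $\Phi(\theta(\cdot,F_1),\beta)=\beta(F_1)$, so $\Phi$ should invert $\theta$.

To make this a proof, we need a proper family of subobjects on which $\alpha$ and $\beta$ are defined. We construct one in the heart of a Bridgeland stability condition determined by $(c,c^*)$. As in [Be], we work on stacks that include unstable objects. Sections extend to them by the quantization method of Teleman [Te] and Halpern-Leistner [HL2].

## 2. Results used

### Sheaves

The Euler form is
$$\chi(x,y)=r_xr_y+\tfrac32(r_xd_y-d_xr_y)+r_xn_y+n_xr_y-d_xd_y .$$

**(S1)** [DL, LP] Let $v$ be the class of a semistable sheaf of dimension at least one. The stack of such sheaves is smooth and irreducible. Either $M(v)$ is a point $V^{\oplus k}$ with $V$ exceptional, or $\chi(v,v)<0$. In the second case, if $r_v>0$, every exceptional $V$ satisfies
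$$\chi(v,V)\le0\ \text{ if }\mu_v-3\le\mu_V\le\mu_v,\qquad \chi(V,v)\le0\ \text{ if }\mu_v\le\mu_V\le\mu_v+3 .$$
The same inequalities then hold for $v^\vee$.

### Stability conditions

For $z=s+i\tau$ in the upper half-plane $\mathbb H$, put
$$p_z=\big(1,\ s,\ \tfrac12(|z|^2-1)\big),\qquad Z_z(x)=-\tfrac12r_x(z^2+1)+d_xz-n_x .$$
Then
$$\chi(p_z,p_z)=\tau^2,\qquad \operatorname{Im}Z_z(x)=\tau(d_x-sr_x),\qquad Z_z(p_{z'})=-\tfrac12(z-z')(z-\bar z').$$
An exceptional bundle has class $r_Vp_\zeta$ with $\zeta=\mu_V+i/r_V$. Call $\zeta$ an *exceptional point*. These points are discrete in $\mathbb H$ and have height at most $1$. Let $U\subset\mathbb H$ be the complement of the exceptional points and of the vertical segments below them.

**(S2)** [Li; LZ, §1] There is a continuous family of stability conditions $\sigma_z=(Z_z,\mathcal P_z)$, $z\in U$, with the support property. The heart $\mathcal P_z(0,1]$ is the tilt of $\operatorname{Coh}\mathbb P^2$ at slope $s$. Up to a change of real coordinates on $\mathbb C$, this is $\sigma_{s,q}$ of [LZ] with $q=(|z|^2-1)/2$.

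Tensoring by $\mathcal O(1)$ takes $\mathcal P_z(\phi)$ to $\mathcal P_{z+1}(\phi)$. The derived dual takes $\mathcal P_z(\phi)$ to $\mathcal P_{-\bar z}(-\phi)$. The last statement is in [Ma] for $\tau>1$, and extends to $U$ by continuity.

Write $\mathcal M_z(v)$ for the stack of $\sigma_z$-semistable objects of class $v$ with phase in $(-1,1]$.

**(S3)** [MS; LZ, §2] Let $v$ be as in (S1). If $s<\mu_v$ and $\tau$ exceeds a bound depending only on $v$, then $\mathcal M_z(v)$ is the stack of Gieseker semistable sheaves. Also, if $\tau>1$ and $0<\phi<1$, then $\operatorname{Ext}^{\ge2}$ vanishes between objects of $\mathcal P_z(\phi)$.

**(S4)** [AHH, §7; BLMNPS; HL1] Suppose $s$ and $\tau^2$ are rational.

- $\mathcal M_z(v)$ is open in the stack of complexes, is of finite type, and has a proper good moduli space.
- Harder–Narasimhan (HN) polygons are constructible and upper semicontinuous in families. The stack of HN filtrations of a given type maps to the stack of objects by a locally closed immersion.
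- If $\psi$ is the phase of an integral class, then membership in $\mathcal A=\mathcal P_z(\psi-1,\psi]$ is an open condition. Quot spaces in $\mathcal A$ satisfy the valuative criterion of properness.

### Derived stacks

All moduli stacks carry their natural derived structure [TV], with tangent complex $R\mathrm{Hom}(X,X)[1]$ at $X$. A stack is *quasi-smooth* if its tangent complex is perfect with amplitude in degrees $\le1$. We use Grothendieck duality as in [GR, DG]. In particular, a proper representable map $\pi$ has a trace $\pi_*\pi^!\to\mathrm{id}$, and $\pi^!$ and its trace commute with quasi-smooth base change.

**(D1)** If $X$ is quasi-smooth, then $\omega_X\cong\det\mathbb L_X[\operatorname{rk}\mathbb L_X]$.

We recall the standard argument. The complex $\omega_X$ is invertible [AG]. Deformation to the normal bundle [Kh] degenerates $X\to\operatorname{Spec}\mathbb C$, equivariantly over $\mathbb A^1$, to the zero section of the total space of $\mathbb T_X[1]$. The formula holds for this zero section, by pullback from the smooth universal case. Finally, a line bundle on $X\times[\mathbb A^1/\mathbb G_m]$ has isomorphic restrictions at $0$ and $1$.

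**(D2)** [GR, vol. II, ch. 9, §5; see also HL2] Let $i\colon S\to X$ be a closed immersion of quasi-smooth stacks of finite type with affine stabilizers. Let $N$ be its normal complex and $L$ a line bundle on $X$. The local cohomology of $L$ along $S$ has an exhaustive increasing filtration with pieces
$$i_*(\operatorname{Sym}^kN\otimes\det N\otimes L)[-\operatorname{rk}N],\qquad k\ge0 .$$
If all pieces have zero cohomology, then $R\Gamma(X,L)\cong R\Gamma(X\setminus S,L)$.

## 3. Walls

If $Z_z(x)\ne0$, the *wall* of $x$ through $z$ is the hyperbolic geodesic
$$C(x,z)=\{z'\in\mathbb H: p_{z'}\in\operatorname{span}(x,p_z)\}.$$
It is vertical exactly when $\operatorname{Im}Z_z(x)=0$.

Let $C$ be a semicircle with centre $\kappa$ and radius $\rho$, and write its points as $z=\kappa+\rho e^{i\pi\phi_z}$. Direct calculation gives
$$\operatorname{Im}\big(e^{-i\pi\phi_z}Z_z(x)\big)=\sin(\pi\phi_z)\,h_C(x),\qquad h_C(x)=-\tfrac12r_x\rho^2-Z_\kappa(x).\tag{1}$$
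So $C$ is a wall of $x$ exactly when $h_C(x)=0$, and then $x$ has phase $\phi_z$ modulo $1$ at $z\in C$. For $x,y\in\ker h_C$ we have
$$\chi(x,y)=(\rho^2-\tfrac94)\,r_xr_y-\big(d_x-(\kappa+\tfrac32)r_x\big)\big(d_y-(\kappa-\tfrac32)r_y\big),\tag{2}$$
as one checks on the classes $p_z$, $z\in C$.

Suppose $\chi(x,x)<0$. If $r_x=0$, the walls of $x$ are concentric. Otherwise its semicircular walls satisfy $(\kappa-\mu_x)^2-\rho^2=-\chi(x,x)/r_x^2$. They are nested on each side of $s=\mu_x$, and their centres move away from $\mu_x$ as they grow.

A wall is *actual* where some semistable object of class $x$ has a subobject of equal phase and non-proportional class. Actual walls are locally finite in $U$.

The next lemma is a form of the comparison argument of Li and Zhao [LZ].

**Lemma 1.** *Let $C^\circ\subset U$ be an arc of the semicircle $C$.*

*(a) The categories $\mathcal P_z(>\phi_z)$, $\mathcal P_z(\ge\phi_z)$ and $\mathcal P_z(\phi_z)$ do not depend on $z\in C^\circ$.*

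*(b) Suppose $C^\circ$ contains the two points with real part $\kappa\pm\frac32$. Then $\operatorname{Ext}^{\ge2}(A,B)=0$ for $z\in C^\circ$, $A\in\mathcal P_z(\le\phi_z)$ and $B\in\mathcal P_z(\ge\phi_z)$.*

*Proof.* (a) Take nearby points $z,z'$, and shift phases so that $\phi_z=\phi_{z'}=0$. The two slicings are at a small distance $\epsilon$. Suppose $X\in\mathcal P_z(>0)$ has a nonzero truncation $B\in\mathcal P_{z'}(-\epsilon,0]$. The truncation triangle shows that $B\in\mathcal P_z(0,\epsilon]$. By (1), $h_C(B)$ is then both positive and nonpositive, which is absurd. The proof for $\ge$ is the same, and the third statement follows.

(b) Call the two points $y$ and $y+3$, so that $\phi_y>\phi_{y+3}$. Then
$$\mathcal P_y(\ge\phi_y)\otimes\mathcal O(3)=\mathcal P_{y+3}(\ge\phi_y)\subset\mathcal P_{y+3}(>\phi_{y+3}).$$
Now use (a) and $\operatorname{Ext}^i(A,B)^*=\operatorname{Hom}(B(3)[i-2],A)$. ∎

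**Lemma 2.** *Let $\chi(v,v)<0$, $z\in U$ and $\operatorname{Im}Z_z(v)\ne0$. Let $\phi$ be the phase of $v$, and assume that $\operatorname{Ext}^{\ge2}$ vanishes on $\mathcal P_z(\phi)$. Let $\mathcal M_+,\mathcal M_-\subset\mathcal M_z(v)$ be the semistable stacks just above and just below $z$.*

*(a) $\mathcal M_-\setminus\mathcal M_+$ has codimension at least $2$ in $\mathcal M_-$.*

*(b) If $\chi(A,B)<0$ for all nonzero $A,B\in\mathcal P_z(\phi)$ with $[A]+[B]=v$, then $\mathcal M_-$ is dense in $\mathcal M_z(v)$.*

*Proof.* The stack $\mathcal M_z(v)$ is smooth of dimension $-\chi(v,v)$. The stack of extensions $0\to A\to X\to B\to0$ in $\mathcal P_z(\phi)$, with fixed classes, is smooth of dimension $-\chi(v,v)+\chi(A,B)$. It is representable over $\mathcal M_z(v)$, so its image has codimension at least $-\chi(A,B)$. Finitely many such images cover the complement of $\mathcal M_\pm$. This proves (b).

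For (a), first let $X$ be stable below $z$ and destabilized by $A$ above $z$. The function $\tau^{-1}\operatorname{Im}(Z(A)\overline{Z(B)})$ is affine in $\tau^2$, with slope $\frac12(d_Ar_B-r_Ad_B)$. This slope must be positive, so $\chi(A,B)\le\chi(B,A)-3$. Since $X$ is simple, $\operatorname{Hom}(B,A)=0$. Hence $\chi(A,B)\le-3$.

A strictly semistable $X\in\mathcal M_-$ is an extension of two objects that are semistable below $z$ and have classes proportional to $v$. Their Euler pairing is negative. If $X\notin\mathcal M_+$, one of them is unstable above $z$. By induction on the divisibility of $v$, this has codimension at least $2$. ∎

## 4. The stability condition attached to $(c,c^*)$

In §§4–6 we assume the hypotheses of Theorem B(1). Put
$$e=(c^*)^\vee,\qquad f=c,\qquad g=e+f .$$
Then $\chi(e,f)=0$, $\chi(e,e)<0$ and $\chi(f,f)<0$. When $r_e>0$, the substitution $(e,f,z)\mapsto(f^\vee,e^\vee,-\bar z)$ preserves all hypotheses. We call it *the symmetry*.

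The geodesic $C_f=\{\chi(e,p_z)=0\}$ is a wall of $f$, and $C_e=\{\chi(p_z,f)=0\}$ is a wall of $e$. With $\rho_x^2=\frac94-\chi(x,x)/r_x^2$ we have
$$\chi(p_z,f)=\tfrac{r_f}2\big(|z-\mu_f-\tfrac32|^2-\rho_f^2\big),\qquad 
\chi(e,p_z)=\begin{cases}\frac{r_e}2\big(|z-\mu_e+\frac32|^2-\rho_e^2\big),&r_e>0,\\ |d_e|\,(s-\mu_f),&r_e=0.\end{cases}$$
The last formula shows that a pair with $r_e=0$ is never obstructed.

**Case $r_e>0$.** Put $\delta=\mu_f-\mu_e>-3$. The equation $\chi(e,f)=0$ reads $(\delta+\frac32)^2=\rho_e^2+\rho_f^2-\frac94$. Since $\rho_e,\rho_f>\frac32$, this gives
$$\max(\rho_e,\rho_f)<\delta+\tfrac32<\rho_e+\rho_f-\tfrac32 .$$
Thus $C_f$ lies in $s<\mu_f$, $C_e$ lies in $s>\mu_e$, and they cross at one point $z_0=s_0+i\tau_0$. Put $w=z_0+i\eta$ and
$$\Omega=\{z:\ \mu_e-3\le s\le\mu_f+3,\ \ \chi(e,p_z)>0,\ \ \chi(p_z,f)>0\}.$$

**Case $r_e=0$.** The two geodesics cross at a point $z_0=\mu_f+i\tau_0$. Put $w=z_0-\eta$ and
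$$\Omega=\{z:\ \operatorname{Re}w\le s\le\mu_f+3,\ \ \chi(p_z,f)>0\}.$$

In both cases $\eta>0$ is sufficiently small. We choose it so that $w$ is rational in the sense of (S4) and lies on no actual wall of $e$ or $f$.

The region $\Omega$ contains no exceptional point. This follows from (S1), together with unobstructedness in the first case and discreteness in the second. Since $\Omega$ is stable under moving upward, we get $w\in\Omega\subset U$.

Write $\mathcal P=\mathcal P_w$. By (1), the phases of $e$ and $f$ at $w$ satisfy
$$-1<\phi_e<0<\phi_f<\phi_e+1 .$$

**Proposition 3.**

*(a) Let $\phi\in\{\phi_e,\phi_f\}+\mathbb Z$. Then $\operatorname{Ext}^{\ge2}(A,B)=0$ for $A\in\mathcal P(\le\phi)$ and $B\in\mathcal P(\ge\phi)$.*

*(b) $\mathcal M_w(e)$ and $\mathcal M_w(f)$ are nonempty, smooth and irreducible. Outside closed substacks of codimension at least $2$, their objects are respectively the derived duals of semistable sheaves of class $c^*$, and semistable sheaves of class $c$.*

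*Proof.* We first treat $e$. Let $z$ lie on the vertical ray from $w$ upward. The wall $C=C(e,z)$ strictly encloses $C_e$, so $\kappa\ge\mu_f+\frac32$ and $\rho>\frac32$.

If $r_e=0$, let $C^\circ$ be the arc over $[\operatorname{Re}w,\kappa+\frac32]$. If $r_e>0$, define $s^*$ by
$$\rho^2-\tfrac94=(\kappa+\tfrac32-\mu_e)(\kappa-\tfrac32-s^*),\tag{3}$$
and let $C^\circ$ be the arc over $(s^*,\kappa+\frac32]$. Here $\mu_e<\kappa-\rho<s^*$. By (2), a point $z'\in C$ has $\chi(e,p_{z'})>0$ exactly when $\operatorname{Re}z'>s^*$. In both cases $C^\circ$ contains $z$ and the points over $\kappa\pm\frac32$.

We claim that $C^\circ\subset U$. Suppose an exceptional point $\zeta$ lies on or above $C^\circ$. Since $\zeta\notin\Omega$, we have $\operatorname{Re}\zeta>\mu_f+3$. Since $\operatorname{Re}\zeta\le\kappa+\frac32$, the exceptional points $\zeta-3,\zeta-6,\dots$ are at least as far from $\kappa$ as $\zeta$ is. So they lie outside $C_e$. One of them has real part in $(\mu_f,\mu_f+3]$, contradicting (S1).

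Lemma 1(b) therefore applies at $z$. Taking $z=w$ gives (a) for $\phi_e$.

Next we check the hypothesis of Lemma 2(b). Let $A,B$ be as there, with $[A]+[B]=e$. By Lemma 1(a), both satisfy $d-sr<0$ along $C^\circ$. If $r_Ar_B\le0$, then (2) gives $\chi(A,B)<0$.

Otherwise both ranks are positive. Since $\chi(A,B)-\chi(B,A)=3r_Ar_B(\mu_B-\mu_A)$, we may assume $\mu_A\le\mu_B$. Then $\mu_A\le\mu_e$ and $\mu_B\le s^*$, and these are not both equalities. Now (2) and (3) give $\chi(A,B)<0$.

Start from the Gieseker chamber given by (S2) and (S3), and apply Lemma 2 at the finitely many actual walls on the ray. This proves (b) for $e$.

If $r_e>0$, the statements for $f$ follow by the symmetry. If $r_e=0$, the radius of $C(f,w)$ tends to infinity as $\eta\to0$. Consider its arc from $w$ leftward to the point over $\kappa-\frac32$. The part of this arc of height at most $1$ has height at least $\tau_0$, and real part in $[\mu_f-O(\eta),\mu_f)$. So for small $\eta$ the arc lies in $U$. Lemma 1 gives (a), and with (S3) it shows that $\mathcal M_w(f)$ is the Gieseker stack. ∎

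**Lemma 4.** *Let $X\in\mathcal P(\phi)$ with $\phi_e\le\phi\le\phi_f$. If $r_e=0$, assume also that $\phi<0$. Then $\chi(X,e)\le0$.*

*Proof.* We may assume $X\ne0$. We have $\chi(p_{z_0},e)=-3(r_es_0-d_e)<0$, so $\chi(p_w,e)<0$.

Follow the wall $C(X,w)$ from $w$ in the direction $ie^{i\pi\phi}$. By the assumption on $\phi$, this ray stays on or outside both semicircles $C(e,w)$ and $C(f,w)$. We claim that it reaches a point $z$ with $\chi(p_z,e)=0$ without leaving $\Omega$.

If $r_e=0$, the ray moves to the right, and $z$ is its point with real part $\mu_f+3$.

If $r_e>0$, the set $D=\{\chi(p_z,e)\le0\}$ is the half-disc bounded by $C_f+3$. Its diameter lies inside the union of the diameters of $C_e$ and $C_f$, so the ray leaves $D$. Points of $D$ outside $C_f$ satisfy $\mu_e<s<\mu_f+3$. This proves the claim.

Thus $X$ remains semistable up to $z$. Write $[X]=\alpha p_w+\beta p_z$, so that $Z_z(X)=\alpha Z_z(p_w)$.

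- If $\phi>0$, the ray moves left, and $Z_z(X)$ and $Z_z(p_w)$ both have positive imaginary part.
- If $\phi<0$, it moves right, and both have negative imaginary part.
- If $\phi=0$, it is vertical, the heart is constant, and both are positive real numbers.

Hence $\alpha>0$, and $\chi(X,e)=\alpha\chi(p_w,e)<0$. ∎

## 5. Extending sections to unstable objects

Put $p=p_{z_0}$ and
$$u_e=-\chi(p,e)>0,\qquad u_f=-\chi(f,p)=3r_f(\mu_f-s_0)\ge0 .$$
Let $\psi\in[\phi_f,\phi_e+1)$ be the phase of $Z_w(u_ef-u_fe)$, and let
$$\mathcal A=\mathcal P(\psi-1,\psi].$$
Define real coordinates by $Z_w(x)=a_w(x)Z_w(e)+b_w(x)Z_w(f)$. Then:

- $a_w\ge0$ on $\mathcal P[\phi_f-1,\phi_f]$;
- $b_w\ge0$ on $\mathcal P[\phi_e,\phi_e+1]$;
- $u_ea_w+u_fb_w\ge0$ on $\mathcal A$.

We define three stacks.

- $\mathfrak B$ consists of the objects of class $g$ in $\mathcal P[\phi_e,\phi_f]$.
- $\mathfrak K$ consists of the objects of class $e$ in $\mathcal P(\psi-1,\phi_f]$ whose HN subobjects all have $b_w\le1$.
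- $\mathfrak Q$ consists of the objects of class $f$ in $\mathcal P[\phi_e,\psi]$ whose HN quotients all have $a_w\le1$.

They are open in the stack of complexes, by (S4). Their HN polygons are bounded, so they have finitely many HN types and are of finite type. By Proposition 3(a), $\operatorname{Ext}^{\ge3}$ vanishes on $\mathcal P(\phi_f-1,\phi_f]$ and on $\mathcal P[\phi_e,\phi_e+1)$. So all three stacks are quasi-smooth.

**Lemma 5.** *Let $x$ be the class of the first HN factor of an unstable $K\in\mathfrak K$. If $\eta$ is small enough, then $\chi(x,g-x)<0$.*

*Proof.* The pair $(a,b)=(a_w(x),b_w(x))$ satisfies
$$0\le a\le1,\qquad 0\le b\le1,\qquad b\,u_f\le(1-a)\,u_e .\tag{4}$$
The last inequality holds because $e-x$ is the class of an object of $\mathcal A$.

Suppose $\chi(x,g-x)\ge0$. The kernel of $Z_w$ is spanned by $p_w$, and $\chi(p_w,p_w)\ge\tau_0^2$. So all such $x$ lie in a finite set independent of $\eta$. Write $x=ae+bf+tp$. By finiteness, for small $\eta$ these coordinates $a,b$ also satisfy (4).

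We claim that $\chi(x,e)\le0$. This is Lemma 4, unless $r_e=0$ and $x$ has phase at least $0$. In that case $0\le\operatorname{Im}Z_w(x)\le\operatorname{Im}Z_w(f)$, that is,
$$0\le d_x-\mu_fr_x+\eta r_x\le\eta r_f .$$
By finiteness, this forces $d_x=\mu_fr_x$ and $r_x\ge0$. Then $\chi(x,e)=-3|d_e|r_x\le0$.

Using $\chi(e,f)=\chi(e,p)=\chi(p,f)=0$, we compute in two ways:
$$\begin{aligned}\chi(x,g-x)&=(1-a)\chi(x,e)+b(1-b)\chi(f,f)+t\,b\,u_f-t^2\tau_0^2\\
&=a(1-a)\chi(e,e)+b(1-b)\chi(f,f)+b(1-a)\chi(f,e)\\&\qquad-t\big((1-a)u_e-b\,u_f\big)-t^2\tau_0^2 .\end{aligned}$$
Here $\chi(e,e)$, $\chi(f,f)$ and $\chi(f,e)=-3(r_ed_f-d_er_f)$ are negative.

The first expression is negative if $t<0$, and the second is negative if $t>0$. So $t=0$, and the second expression forces $x\in\{0,e,g\}$. Clearly $x\ne0,e$. Also $x\neq g$, since $-f$ is not the class of an object of $\mathcal A$. This is a contradiction. ∎

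Define line bundles
$$L_f=\det R\mathrm{Hom}(K,f)^{-1}\ \text{ on }\mathfrak K,\qquad L_e=\det R\mathrm{Hom}(e,Q)^{-1}\ \text{ on }\mathfrak Q .$$

**Proposition 6.** *Restriction gives isomorphisms*
$$H^0(\mathfrak K,L_f)\cong H^0(\mathcal M_w(e),L_f),\qquad H^0(\mathfrak Q,L_e)\cong H^0(\mathcal M_w(f),L_e).$$

*Proof.* Remove the unstable strata of $\mathfrak K$ one at a time, in order of decreasing area of the HN polygon. At each step the stratum $S$ is closed. Give it the derived structure of the stack of HN filtrations. It is quasi-smooth, by the vanishing of $\operatorname{Ext}^{\ge3}$.

Let $K_1$ be the first HN factor, of class $x$, and put $K''=K/K_1$. Then $S$ is the total space of $R\mathrm{Hom}(K'',K_1)[1]$ over $\mathcal M_w(x)\times S''$, where $S''$ parametrizes the filtered objects $K''$. Let $\mathbb G_m$ act by scaling $K_1$. The weights are as follows.

- $R\mathrm{Hom}(K'',K_1)$ has weight $1$. So the direct image of $\mathcal O_S$ has weights $\le0$.
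- The normal complex $N$ is an extension of $R\mathrm{Hom}(K_1,K'')[1]$, of weight $-1$, and a complex pulled back from $S''$, of weight $0$.
- $\det N\otimes L_f$ is pulled back from the base, with weight $\chi(x,e-x)+\chi(x,f)=\chi(x,g-x)$. This is negative by Lemma 5.

So the direct image of $\operatorname{Sym}^kN\otimes\det N\otimes L_f$ on $\mathcal M_w(x)\times S''$ has only negative weights. Hence it has no cohomology, and (D2) applies.

If $r_e=0$, then $\psi=\phi_f$ and $\mathfrak Q=\mathcal M_w(f)$. If $r_e>0$, the statement for $\mathfrak Q$ follows by the symmetry. Its phase interval is closed at both ends, but this does not affect (4), and (4) itself excludes $x=g$ because $u_e,u_f>0$. ∎

## 6. The trace

A perfect complex $\mathcal C$ of rank $0$ and amplitude $[0,1]$ has a canonical section $\theta_{\mathcal C}$ of $\det\mathcal C^{-1}$. Locally it is the determinant of the differential. The next lemma is a form of the classical transformation law for residues.

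**Lemma 7.** *Let $\mathcal C$ be such a complex on a quasi-smooth stack $Y$. Let $\xi\colon\mathcal O\to\mathcal C$ be a section whose derived zero locus $j\colon Y_0\to Y$ is a quasi-smooth stack. Then $\theta_{\mathcal C}$ factors as*
$$\mathcal O_Y\to j_*\mathcal O_{Y_0}\xrightarrow{\ j_*\iota\ }j_*j^!(\det\mathcal C^{-1})\xrightarrow{\ \mathrm{Tr}_j\ }\det\mathcal C^{-1},$$
*where $\iota$ is an isomorphism.*

*Proof.* The stack $P$ of such complexes is smooth, with the spaces of square matrices as smooth charts. Let $T\to P$ be the stack of pairs $(\mathcal C,\xi)$. Over the chart of $n\times n$ matrices $m$, it is the spectrum of
$$R=\mathbb C[m,y]/(my),\qquad y=(y_1,\dots,y_n)^t .$$
This is an ordinary complete intersection of dimension $n^2$. The zero section $P\to T$ is given by $R/(y)$, which is smooth of the same dimension.

By linkage of complete intersections, $R\mathrm{Hom}_R(R/(y),R)$ is concentrated in degree $0$, and is freely generated over $R/(y)$ by $\det m$. These are statements about ordinary sheaves, so they glue. This proves the lemma on $T$.

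Let $h\colon Y\to T$ be the classifying map, so that $Y_0=Y\times_TP$. Then $\mathbb L_h|_{Y_0}=\mathbb L_{Y_0/P}$. Since $Y_0$ is quasi-smooth and $P$ is smooth, $h$ is quasi-smooth near $Y_0$. So $j_*$, $j^!$ and the trace commute with pullback by $h$. ∎

Beilinson's resolution of the diagonal filters $R\mathrm{Hom}(K,Q)$ by external tensor products. Taking determinants gives
$$\det R\mathrm{Hom}(K,Q)^{-1}\cong L_f\boxtimes L_e\quad\text{on }\mathfrak K\times\mathfrak Q.\tag{5}$$
Put $W_e=H^0(\mathcal M_w(e),L_f)$ and $W_f=H^0(\mathcal M_w(f),L_e)$. Both are finite-dimensional, by (S4). On $\mathcal M_w(e)\times\mathcal M_w(f)$, the complex $R\mathrm{Hom}(K,Q)$ has amplitude $[0,1]$ by Proposition 3(a). So it defines a tensor $\theta\in W_e\otimes W_f$.

**Proposition 8.** *The tensor $\theta$ is nondegenerate.*

*Proof.* **Step 1: a proper family of subobjects.** Let $\mathcal Z$ be the derived stack of exact sequences
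$$0\to K\to G\to Q\to0\quad\text{in }\mathcal A,\qquad G\in\mathfrak B,\quad [K]=e .$$
Subobjects of $G$ have phases at most $\phi_f$, and quotients have phases at least $\phi_e$. Hence subobjects have $b_w\le1$ and quotients have $a_w\le1$. So $K\in\mathfrak K$ and $Q\in\mathfrak Q$.

In particular $\mathcal Z$ is of finite type. By (S4), the forgetful map $\pi\colon\mathcal Z\to\mathfrak B$ is representable and proper.

The tangent complex of $\mathcal Z$ is an extension of $R\mathrm{Hom}(K,K)[1]$ by $R\mathrm{Hom}(Q,G)[1]$. Since $Q,G\in\mathcal P[\phi_e,\phi_e+1)$, the stack $\mathcal Z$ is quasi-smooth. The relative tangent complex of $\pi$ is $R\mathrm{Hom}(K,Q)$, of rank $0$. Applying (D1) to $\mathcal Z$ and to $\mathfrak B$, and using (5), we get
$$\pi^!\mathcal O_{\mathfrak B}\cong (L_f\boxtimes L_e)|_{\mathcal Z}.$$
This is the identification of theta with ramification.

**Step 2: the pairing.** Let $\alpha\in W_e$ and $\beta\in W_f$. Extend them by Proposition 6, and form
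$$\mathrm{Tr}_\pi\big(\alpha(K)\beta(Q)\big)\in H^0(\mathfrak B,\mathcal O).$$
Pull this function back along the direct sum map $\mathcal M_w(e)\times\mathcal M_w(f)\to\mathfrak B$. The source is nonempty, smooth and irreducible, and has a proper good moduli space. So the result is a constant, which we call $\Phi(\alpha,\beta)$. It is bilinear in $\alpha$ and $\beta$.

**Step 3: the reproducing property.** Fix $E_0\in\mathcal M_w(e)$ and $F_0\in\mathcal M_w(f)$. We claim that
$$\Phi\big(\theta(\cdot,F_0),\beta\big)=0\iff\beta(F_0)=0.\tag{6}$$

Let $\mathfrak B'$ be the stack of pairs $(G,\gamma)$, where $G\in\mathfrak B$ and $\gamma\colon G\to F_0$ is an epimorphism in $\mathcal A$. It is open in the total space of $R\mathrm{Hom}(G,F_0)$, which has amplitude $[0,1]$ by Proposition 3(a). So $\mathfrak B'\to\mathfrak B$ is quasi-smooth. We may therefore compute the trace after base change to $\pi'\colon\mathcal Z'\to\mathfrak B'$.

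The complex $\mathcal C=R\mathrm{Hom}(K,F_0)$ has amplitude $[0,1]$ on all of $\mathfrak K$, again by Proposition 3(a). Hence $\theta_{\mathcal C}$ is the extension of $\theta(\cdot,F_0)$ to $\mathfrak K$, up to a nonzero scalar.

On $\mathcal Z'$, the composite $K\to G\to F_0$ is a section $\xi$ of $\mathcal C$. Its derived zero locus parametrizes factorizations of $\gamma$ through a map $Q\to F_0$. Such a map is an epimorphism between objects of the same class, so it is an isomorphism. Thus the zero locus is a section $j\colon\mathfrak B'\to\mathcal Z'$ of $\pi'$, along which $Q=F_0$.

Apply Lemma 7. Traces compose and $\pi'j=\mathrm{id}$, so
$$\mathrm{Tr}_{\pi'}\big(\theta_{\mathcal C}\,\beta(Q)\big)=(\text{a unit on }\mathfrak B')\cdot\beta(F_0).$$
Evaluating at the projection $E_0\oplus F_0\to F_0$ proves (6).

The same argument applies to monomorphisms $E_0\to G$ and the complex $R\mathrm{Hom}(E_0,Q)$. It gives
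$$\Phi\big(\alpha,\theta(E_0,\cdot)\big)=0\iff\alpha(E_0)=0.\tag{7}$$

**Step 4: conclusion.** The sections $\theta(\cdot,F_0)$ span a subspace of $W_e$ of dimension $\operatorname{rk}\theta$. By (6), $\Phi$ embeds $W_f$ in the dual of this subspace. So $\dim W_f\le\operatorname{rk}\theta$. By (7), also $\dim W_e\le\operatorname{rk}\theta$. ∎

**Proof of Theorem B(1).** Sections of the determinant bundles on $M(c)$ and $M(c^*)$ are the same as sections on the corresponding stacks. Also $R\mathrm{Hom}(\mathcal E^\vee,\mathcal F)=R\Gamma(\mathcal E\otimes\mathcal F)$. So Proposition 3(b) and Hartogs' theorem give injections
$$H^0\big(M(c^*),\lambda_{c^*}(c)\big)\hookrightarrow W_e,\qquad H^0\big(M(c),\lambda_c(c^*)\big)\hookrightarrow W_f$$
that carry $\theta$ to $\theta$. By Proposition 8, both injections are bijections and SD is an isomorphism. ∎

## 7. The remaining cases

It remains to treat obstructed pairs, and pairs in which one moduli space is a point.

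**Lemma 9.** *Let $\mathcal E$ and $F$ be semistable sheaves, with $\mathcal E$ of positive rank. Put $E=\mathcal E^\vee$, $e=[E]$ and $f=[F]$. Assume $\mu_e<\mu_f$ and $R\mathrm{Hom}(E,F)=0$. Let $z_1=\mu_e-\frac32+i\rho_e$ be the top of $C_f$. Then $F$ is semistable on the whole vertical ray from $z_1$ upward.*

*Proof.* We have $\rho_e^2\ge\frac54$, so the ray lies in $U$. At $z_1$, the class $f$ has phase $\frac12$, and $\chi(e,\cdot)=r_eh_{C_f}$. By (S2), $E\in\mathcal P_{z_1}[0,1)$ and $E(-3)\in\mathcal P_{z_1}[-1,0)$.

Suppose $F$ is unstable at $z_1$, with first HN factor $A$ and quotient $B$. The phases of $B$ are less than $1$, so
$$\operatorname{Hom}(E,A)=\operatorname{Hom}(E,B[-1])=0 .$$
Also $\operatorname{Ext}^i(E,A)=0$ for $i<0$ and $i\ge2$, by phases and Serre duality. Thus $\chi(e,A)\le0$. By (1), $A$ has phase at most $\frac12$, a contradiction.

By (S3), $F$ is also semistable high on the ray. The heart is constant along the ray, and the condition for a subobject to destabilize is affine in $\tau^2$. So $F$ is semistable in between. ∎

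The next lemma is due to Li [Li]. We include the short proof.

**Lemma 10.** *Let $V$ be exceptional, with exceptional point $\zeta$. Suppose $\operatorname{Re}z<\mu_V$ and the geodesic segment $[z,\zeta)$ lies in $U$. Then $V$ is $\sigma_z$-semistable.*

*Proof.* Suppose not, and move down vertically from the Gieseker chamber to $z$. At some point $z'$, $V$ is semistable and has a subobject $A$ of equal phase and non-proportional class. The segment $[z',\zeta)$ lies in $U$ and on $C(V,z')$. By Lemma 1(a), $|Z(A)|\le|Z(V)|$ along it. Since $Z_\zeta(V)=0$, we get $Z_\zeta(A)=0$. So $[A]$ is proportional to $[V]$, a contradiction. ∎

**Proof of Theorem B(2).** Let $V_0$ be an obstructing bundle, so that $r_e>0$. Suppose $\theta(\mathcal E,F)\ne0$.

The exceptional point of $V_0$ lies outside $C_e$ and $C_f$. Choose a wall $C$ of $f$ that encloses $C_f$, passes just below this point, and contains no exceptional point. Consider the arc of $C$ over $[\mu_e-\frac32,\mu_{V_0}]$. On this arc, $\chi(p_z,f)$ is affine in $s$ and positive at both ends. So it is positive throughout.

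Finitely many exceptional points lie above the arc. Let $\zeta$ be the leftmost, with bundle $V$. Then $\chi(V,f)>0$ and $\mu_V<\mu_f$.

Let $z$ move along the arc, with $\operatorname{Re}z$ increasing to $\mu_V$. By Lemmas 9 and 1(a), $F$ is $\sigma_z$-semistable, with phase bounded away from $1$. By Lemma 10, $V$ is $\sigma_z$-semistable. Its phase tends to $1$, because $Z_z(V)=-\frac12r_V(z-\zeta)(z-\bar\zeta)$ tends to a negative real number.

So $\operatorname{Hom}(V,F)=0$. Also $\operatorname{Ext}^2(V,F)=0$, by slopes. This contradicts $\chi(V,f)>0$. ∎

**Proof of Theorem A.** If both moduli spaces have positive dimension, apply Theorem B. If both are points, the statement is trivial.

So let one of them be the point $(V^\vee)^{\oplus k}$, with $V$ exceptional. Let $f$ be the other class, so that $\chi(V,f)=0$ and $\chi(f,f)<0$. Put $L=\det R\mathrm{Hom}(V,\cdot)^{-k}$. Given that $\theta\ne0$, we must show that $h^0(M(f),L)=1$.

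If $\mu_f\le\mu_V$, then $\operatorname{Hom}(V,F)=0$ for every $F\in M(f)$. So $\theta$ trivializes $L$, and we are done.

Let $\mu_f>\mu_V$, and take $z_1$ as in Lemma 9 with $e=[V]$. The segment from $z_1$ to the exceptional point of $V$ lies outside $C_f$, apart from $z_1$ itself. Every exceptional $V'$ with $\mu_V-\frac32\le\mu_{V'}<\mu_V$ has $\chi(V,V')\le0$ by stability, so its point lies on or inside $C_f$. Thus Lemma 10 applies, and $V$ is $\sigma_{z_1}$-semistable. Its phase exceeds $\frac12$, since $\chi(V,V)>0$.

Also $V(-3)\in\mathcal P_{z_1}(\le0)$. Since $\chi(V,f)=0$, it follows that $R\mathrm{Hom}(V,F)=0$ for all $F\in\mathcal M_{z_1}(f)$. So $L$ is trivial on $\mathcal M_z(f)\subset\mathcal M_{z_1}(f)$, for $z$ just above $z_1$.

The stack $\mathcal M_z(f)$ is nonempty by Lemma 9. By (S3) and Lemma 2(a), it is smooth and irreducible, and its Gieseker semistable locus has complement of codimension at least $2$. Therefore
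$$H^0(M(f),L)\hookrightarrow H^0(\mathcal M_z(f),\mathcal O)=\mathbb C .\qquad∎$$
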